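\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[A Jensen formula and analytic capacity]{A Jensen formula for the Cauchy transform and an exact description of analytic capacity by positive measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
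Let $\mu$ be a compactly supported probability measure on $\C$, and let $b_\mu(t)$ be the number of components of the set where the potential $\int\log|z-w|\,d\mu(w)$ is less than $t$. We prove that the analytic capacity of an arbitrary compact set $K$ is given \emph{exactly} by
\begin{equation*}
\log\gamma(K)=\max_{\supp\mu\subset K}\ \lim_{T\to\infty}\left(T-\int_{-\infty}^{T}b_\mu(t)\,dt\right).
\end{equation*}
Earlier descriptions of $\gamma$ by positive measures hold only up to multiplicative constants.

We also prove a Jensen formula that converts such counts of components into logarithmic integrals of the Cauchy transform $\CC\mu$. For open sets $G$ it gives $\log\gamma(G)=\sup\left(-1-\int\log|\CC\mu|\,d\mu\right)$, taken over bounded probability densities compactly supported in $G$. It further shows that the distribution of $\CC\mu$ with respect to $\mu$ is a Jensen measure, and we prove that every Jensen measure is a limit of such distributions. As a result, the inequalities of M. Riesz and Kolmogorov hold between $\re\CC\mu$ and $\im\CC\mu$, with the same best constants as on the circle.
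\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The analytic capacity of a compact set $K\subset\C$,
\begin{equation*}
\gamma(K)\equiv\sup\left\{|f'(\infty)|:\ f\text{ holomorphic in }\widehat\C\setminus K,\ |f|\le1\right\},
\end{equation*}
was introduced by Ahlfors \cite{Ahl}, and vanishes precisely when $K$ is removable for bounded holomorphic functions. A central difficulty in Painlev\'e's problem is that the competitors $f$ are Cauchy transforms of complex distributions rather than of positive measures. Following work of Melnikov \cite{Mel}, David \cite{Dav} and others, Tolsa \cite{Tol2} overcame this by proving that $\gamma(K)$ is \emph{comparable} to $\gamma_+(K)$, the largest mass of a positive measure on $K$ with Cauchy transform bounded by $1$. See \cite{Tol3} for a current survey.

The known \emph{exact} formulas are of a different type. They minimize over holomorphic functions when $K$ is smoothly bounded \cite{Gara}, or over complex densities when $K$ is a finite union of arcs \cite{Mur}. For recent work on exact properties of $\gamma$ see \cite{Sub} and \cite{Zho}. Logarithmic capacity, on the other hand, has an exact description by positive measures that is valid for every compact set (see e.g. \cite{Ran}). With
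\begin{equation*}
U^\mu(z)\equiv\int\log|z-w|\,d\mu(w),\qquad \CC\mu(z)\equiv2\partial U^\mu(z)=\int\frac{d\mu(w)}{z-w},
\end{equation*}
Frostman's theorem gives
\begin{equation}
\log\capa(K)=\max_\mu\ \inf_{\C}U^\mu, \label{frostman}
\end{equation}
where $\mu$ ranges over the probability measures on $K$. As far as we know, it has remained open whether analytic capacity has an exact description of this kind.

Our first aim is to give one. It differs from (\ref{frostman}) by a topological correction, which we now define.

\begin{definition}
Let $V:\C\to[-\infty,\infty)$ be upper semicontinuous. A \emph{basin} of $V$ at level $t$ is a bounded component of the open set $\{V<t\}$, and $b_V(t)\in\{0,1,\dots,\infty\}$ is the number of such basins. For a compactly supported probability measure $\mu$ we write $b_\mu\equiv b_{U^\mu}$ and
\begin{equation*}
\Lambda(\mu)\equiv\lim_{T\to\infty}\left(T-\int_{-\infty}^Tb_\mu(t)\,dt\right)=\inf U^\mu-\int_{\inf U^\mu}^\infty\left(b_\mu(t)-1\right)dt\ \in[-\infty,\infty).
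\end{equation*}
\end{definition}

Denote by $\PP$ the class of probability measures on $\C$ with bounded, compactly supported density. For $\mu\in\PP$ the function $\CC\mu$ is bounded and uniformly continuous. For an open set $G$, let $\gamma(G)$ be the supremum of $\gamma(K)$ over compact $K\subset G$.

\begin{theorem}[Exact formula for analytic capacity]
\label{capacity theorem}For every nonempty compact set $K\subset\C$,
\begin{equation}
\log\gamma(K)=\max\left\{\Lambda(\mu):\ \mu\text{ is a probability measure on }K\right\}. \label{main compact}
\end{equation}
In particular, $K$ is nonremovable if and only if it carries a probability measure $\mu$ with $U^\mu$ bounded below and $\int_\R(b_\mu(t)-1)_+\,dt<\infty$. Moreover, for every nonempty open set $G$,
\begin{equation}
\log\gamma(G)=\sup\left\{-1-\int\log|\CC\mu|\,d\mu:\ \mu\in\PP,\ \supp\mu\subset G\right\}. \label{main open}
\end{equation}
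\end{theorem}

\begin{remark}
The closest earlier result is due to Widom \cite{Wid}, who used the integral of the Betti numbers of the level domains of a Green function to construct bounded holomorphic functions. His theorem gives $\log\gamma(K)\ge\Lambda(\mu)$ when $\mu$ is the equilibrium measure of $K$, and this inequality is in general strict. For example, put masses $m$ and $1-m$ uniformly on circles of radii $r_1$ and $r_2$, and let the distance between the circles tend to infinity. Then
\begin{equation*}
\Lambda(\mu)\to m\log\frac{r_1}{m}+(1-m)\log\frac{r_2}{1-m}.
\end{equation*}
The equilibrium measure corresponds to $m=\frac12$, while the maximum over $m$ is the correct value $\log(r_1+r_2)$.
\end{remark}

Formula (\ref{main open}) depends only on the distribution $\lambda_\mu\equiv(\CC\mu)_*\mu$ of the Cauchy transform with respect to its own measure. Our second aim is to determine which distributions occur. For Hilbert transforms on the line, this type of question goes back to Boole; see \cite{MaSo} and the references given there. In the plane the known constraints are algebraic. Integrating $\overline\partial(\CC\mu)^{k+1}$ gives
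\begin{equation}
\int(\CC\mu)^k\,d\mu=0,\qquad k\ge1, \label{representing}
\end{equation}
so that $\lambda_\mu$ is a representing measure for the origin. Identities of this kind are used in \cite{ToVe} and \cite{MePoVo}. The case $k=2$ shows that $\re\CC\mu$ and $\im\CC\mu$ have equal norms in $L^2(\mu)$; compare \cite{ChMaPrTo}. However, the theorem of M. Riesz can fail for representing measures when $p$ is not an even integer, whereas it holds for Jensen measures (see \cite{Gam}). Here a \emph{Jensen measure} is a compactly supported probability measure $\lambda$ such that $v(0)\le\int v\,d\lambda$ for all subharmonic $v$ on $\C$.

\begin{theorem}[Distribution of the Cauchy transform]
\label{distribution theorem}For every $\mu\in\PP$ and every subharmonic function $v$ on $\C$,
\begin{equation}
v(0)\le\int v(\CC\mu)\,d\mu. \label{jensen inequality}
\end{equation}
Conversely, the measures $\lambda_\mu$, $\mu\in\PP$, are dense in the set of Jensen measures, in the weak topology defined by all continuous functions on $\C$. Moreover, for every continuous $h:\C\to\R$,
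\begin{equation}
\inf_{\mu\in\PP}\int h(\CC\mu)\,d\mu=\inf_f\int_0^{2\pi}h\left(f(e^{i\theta})\right)\frac{d\theta}{2\pi}, \label{transference}
\end{equation}
where $f$ ranges over the functions holomorphic near the closed unit disc with $f(0)=0$.
\end{theorem}

\begin{corollary}
\label{sharp}Let $1<p<\infty$ and $p^*=\max\{p,\frac p{p-1}\}$. For all $\mu\in\PP$ and $t>0$,
\begin{eqnarray}
\left\Vert\im\CC\mu\right\Vert_{L^p(\mu)}&\le&\cot\frac{\pi}{2p^*}\ \left\Vert\re\CC\mu\right\Vert_{L^p(\mu)}, \label{riesz}\\
t\,\mu\left\{|\im\CC\mu|>t\right\}&\le&D\left\Vert\re\CC\mu\right\Vert_{L^1(\mu)},\qquad D\equiv\frac{1+3^{-2}+5^{-2}+\cdots}{1-3^{-2}+5^{-2}-\cdots}, \label{kolmogorov}
\end{eqnarray}
and both constants are best possible.
\end{corollary}

No growth or doubling constant enters these inequalities. In the appendix we extend them to principal values for singular measures.

\begin{problem}
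The criterion in Theorem \ref{capacity theorem} is potential theoretic rather than metric, and we do not deduce Tolsa's theorem from it. Does (\ref{main open}) lead to a short proof of $\gamma\le C\gamma_+$ with an explicit constant?
\end{problem}

The proofs use no Calder\'on-Zygmund theory. Their main points are these.

\begin{enumerate}
\item For a smooth real function $\Phi$, the form $\log|\nabla\Phi|\,\Delta\Phi\,dx\wedge dy$ has an explicit primitive away from the critical points. Its residues are the critical values, and this expresses $\int\log|\CC\mu-a|\,d\mu$ as a signed sum of critical values of $U^\mu-\re(az)$.

\item By the maximum principle, basins of subharmonic functions have no holes. The signed sum is therefore the integral of a \emph{nonnegative} count. This is the Jensen formula, Theorem \ref{jensen formula}.

\item A Perron argument in Proposition \ref{upper bound} replaces an arbitrary potential by one that is locally constant near $K$, without increasing the number of basins. For such potentials $\Lambda$ is an entropy, which Garabedian's classical theory compares with $\gamma$.

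\item The functional $\Lambda$ is upper semicontinuous under weak convergence, which yields an extremal measure on $K$ itself.

\item For the converse in Theorem \ref{distribution theorem}, we replace a measure by a fine array of small copies of other measures. A related use of arrays of discs appears in \cite{JaNa}.
\end{enumerate}

\section{Preliminaries: basins of subharmonic functions}

Let $\mu$ be a probability measure supported in $\{|z|\le R\}$. Since $U^\mu\to+\infty$ at infinity, all components of $\{U^\mu<t\}$ are basins. If $b_\mu(t)\ge m$, then $b_\mu(s)\ge m$ for all $s<t$ close to $t$, and so $b_\mu$ is a Borel function. We have $U^\mu\le\log2R$ on the disc, and outside the disc $U^\mu$ increases along rays from the origin. Hence $\{U^\mu<t\}$ is star-shaped for $t>\log2R$, and
\begin{equation}
\Lambda(\mu)=T-\int_{-\infty}^Tb_\mu(t)\,dt,\qquad\text{for every }T>\log2R. \label{finite T}
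\end{equation}

\subsection{Regular levels}

Closed curves are oriented counterclockwise. For real $V$, the function $2\partial V=V_x-iV_y$ is the complex conjugate of the gradient.

\begin{lemma}
\label{jordan}Let $V$ be continuous and subharmonic on $\C$, and smooth with nonvanishing gradient near $\{V=t\}$. Then every basin at level $t$ is a Jordan domain, and $2\partial V$ has winding number $-1$ along its boundary.
\end{lemma}

\begin{proof}
The boundary of a basin $L$ is a finite union of smooth Jordan curves on which $V=t$. Let $L'$ be the interior of the outer one. Then $V\le t$ in $L'$ by the maximum principle. A point of $L'$ with $V=t$ would be a local maximum, and hence a critical point at level $t$. So $V<t$ in $L'$, and $L=L'$. On $\partial L$ the gradient is a positive multiple of the outer normal, so its conjugate has winding number $-1$.
\end{proof}

\subsection{Semicontinuity}

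\begin{lemma}
\label{usc}If $\mu_k$ are probability measures supported in a fixed disc and $\mu_k\to\mu$ weakly, then $\Lambda(\mu)\ge\limsup_k\Lambda(\mu_k)$.
\end{lemma}

\begin{proof}
Write $U_k=U^{\mu_k}$, $U=U^\mu$ and $\beta(s)=\liminf_kb_{\mu_k}(s)$. Let $z_1,\dots,z_m$ lie in distinct basins of $U$ at level $t$, and let $\max_iU(z_i)<s<t$. Since the logarithm is upper semicontinuous, $\limsup_kU_k(z_i)\le U(z_i)$, and so $U_k(z_i)<s$ for large $k$. We claim that for large $k$ these points lie in distinct basins of $U_k$ at level $s$.

If not, then after relabelling and passing to a subsequence, there are paths $\Gamma_k\subset\{U_k<s\}$ from $z_1$ to $z_2$. They are uniformly bounded, and we may assume that they converge in the Hausdorff metric to a continuum $\Gamma$. It suffices to show that $U\le s$ on $\Gamma$, since $\Gamma$ then joins $z_1$ to $z_2$ in $\{U<t\}$.

For this we use Beurling's device of circular projection. Fix $z\in\Gamma$ with $U(z)>-\infty$, and let $0<r<\frac12|z_1-z_2|$. For large $k$, the path $\Gamma_k$ meets each circle $|w-z|=\rho$ with $\frac r2\le\rho\le r$. On that circle $|w-y|\ge\left|\rho-|y-z|\right|$. Averaging over $\rho$ gives
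\begin{equation*}
s\ge\int g_r(|y-z|)\,d\mu_k(y),\qquad\text{where }g_r(d)\equiv\frac2r\int_{r/2}^r\log|\rho-d|\,d\rho.
\end{equation*}
As $g_r$ is continuous on $[0,\infty)$, the same inequality holds for $\mu$. Now $g_r(d)-\log d$ is a continuous function of $d/r\in(0,\infty)$ that tends to $+\infty$ at $0$ and to $0$ at $\infty$. In particular it is bounded below. Letting $r\to0$ and using Fatou's lemma, we obtain $s\ge U(z)$, which proves the claim.

Thus if $b_\mu(t)\ge m$, then $\beta\ge m$ on some interval $(t-\delta,t)$. Every point of the set $\{b_\mu\ge m>\beta\}$ is therefore isolated from the left in that set, and so the set is countable. It follows that $b_\mu\le\beta$ almost everywhere. Fatou's lemma and (\ref{finite T}) complete the proof.
\end{proof}

\section{The Jensen formula}

\subsection{A primitive and its residues}

Let $\Phi$ be smooth and real, and put $F=2\partial\Phi$ and $\ast d\Phi=\Phi_x\,dy-\Phi_y\,dx$. Then $F\,dz=d\Phi+i\ast d\Phi$. Where $F\ne0$ we have
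\begin{equation*}
d\log F\wedge F\,dz=d(F\,dz)=i\,\Delta\Phi\,dx\wedge dy,
\end{equation*}
and the imaginary part of this identity reads
\begin{equation*}
d\log|F|\wedge\ast d\Phi+d\arg F\wedge d\Phi=\Delta\Phi\,dx\wedge dy.
\end{equation*}
Consequently the single-valued form
\begin{equation}
\omega\equiv\left(\log|F|-1\right)\ast d\Phi-\Phi\,d\arg F\qquad\text{satisfies}\qquad d\omega=\log|F|\,\Delta\Phi\,dx\wedge dy. \label{primitive}
\end{equation}

We will need three boundary terms. First let $c$ be a zero of $F$ at which the real Jacobian is nonzero, or an isolated zero near which $F$ is holomorphic. On the circle $|z-c|=r$ we have $|F|\left(1+\left|\log|F|\right|\right)\to0$ and $|d\arg F|\le Cr^{-1}|dz|$, so that
\begin{equation}
\lim_{r\to0}\int_{|z-c|=r}\omega=-2\pi\,\Phi(c)\deg_cF, \label{residue}
\end{equation}
where $\deg_cF$ is the local degree.

Next let $\mu$ be a compactly supported probability measure, and set
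\begin{equation*}
\Phi_a\equiv U^\mu-\re(az),\qquad\text{so that }F=\CC\mu-a=-a+\frac1z+O(|z|^{-2}).
\end{equation*}
If $a=0$, then on $|z|=R$ we have $\log|F|=-\log R+O(R^{-1})$ and $\Phi_0=\log R+O(R^{-1})$. The forms $\ast d\Phi_0$ and $d\arg F$ have integrals $2\pi$ and $-2\pi$ over this circle, with bounded total variation. Hence
\begin{equation}
\lim_{R\to\infty}\int_{|z|=R}\omega=-2\pi,\qquad a=0. \label{infinity zero}
\end{equation}
If $a\ne0$, then $\log F$ is single-valued near infinity, and we may integrate the second term of $\omega$ by parts. The coefficient of $z^{-1}$ in $F\log F-F$ is $\log(-a)$, and so for large $R$,
\begin{equation}
\int_{|z|=R}\omega=\im\int_{|z|=R}(F\log F-F)\,dz=2\pi\log|a|,\qquad a\ne0. \label{infinity a}
\end{equation}

\subsection{Counting the basins}

\begin{theorem}[Jensen formula]
\label{jensen formula}Let $\mu\in\PP$ have a smooth density, and let $a$ be a regular value of the smooth map $\CC\mu:\C\to\C$. Then
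\begin{eqnarray}
\int\log\left|1-\frac{\CC\mu}{a}\right|d\mu&=&\int_\R b_{\Phi_a}(t)\,dt,\qquad\text{if }a\ne0, \label{formula a}\\
\int\log|\CC\mu|\,d\mu&=&-1-\Lambda(\mu),\qquad\text{if }a=0. \label{formula zero}
\end{eqnarray}
\end{theorem}

\begin{proof}
The function $\Phi=\Phi_a$ has finitely many critical points, all nondegenerate. Since $\Delta\Phi=2\pi\mu\ge0$, each of them is either a local minimum, where $\deg F=-1$, or a saddle, where $\deg F=1$. Apply Stokes' theorem to (\ref{primitive}) on a large disc with small discs about the critical points removed. By (\ref{residue}), (\ref{infinity zero}) and (\ref{infinity a}),
\begin{equation}
\int\log|\CC\mu-a|\,d\mu=\sum_{\text{saddles}}\Phi(c)-\sum_{\text{minima}}\Phi(c)+\begin{cases}\log|a|&\text{if }a\ne0,\\-1&\text{if }a=0.\end{cases} \label{critical sum}
\end{equation}
Let $m(t)$ and $s(t)$ be the numbers of minima and of saddles in $\{\Phi<t\}$. We claim that for every regular value $t$ of $\Phi$,
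\begin{equation}
b_\Phi(t)=m(t)-s(t). \label{count}
\end{equation}
By Lemma \ref{jordan}, each basin contains one more minimum than it contains saddles. This proves (\ref{count}) when $a=0$, since $\{\Phi<t\}$ is then bounded.

When $a\ne0$ we must also account for the unbounded part of $\{\Phi<t\}$. Rotate coordinates so that $\Phi=U^\mu+|a|x$. Choose a square $Q=[-R,R]^2$ so large that $|\nabla U^\mu|<\frac1{10}|a|$ off its interior, that $\Phi<t$ on its left side, and that $\Phi>t$ on its right side. All critical points lie inside $Q$, and on $\partial Q$ the gradient makes an angle less than $\eta\equiv\arcsin\frac1{10}$ with the positive $x$-axis. The level set $\{\Phi=t\}$ therefore meets $\partial Q$ in just two points, one on each horizontal side, and these are the endpoints of a level arc $\Gamma\subset Q$.

Let $W$ be the part of $Q$ to the left of $\Gamma$. As in Lemma \ref{jordan}, we have $\Phi<t$ in $W$. Since $\Phi$ decreases along horizontal rays going left from $Q$, the set $W$ lies in an unbounded component of $\{\Phi<t\}$. On the boundary of the other part of $Q$ we have $\Phi\ge t$, so any point of $\{\Phi<t\}$ in that part belongs to a basin. It remains to show that $\nabla\Phi$ has winding number zero along $\partial W$.

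The curve $\partial W$ has four corners. Two of the exterior angles equal $\frac\pi2$, and the other two are within $\eta$ of $\frac\pi2$. By the theorem of turning tangents, the net turning along $\Gamma$ is at most $2\eta$ in absolute value. The same holds for the change in the argument of $\nabla\Phi$, which is normal to $\Gamma$. Along the rest of $\partial W$ this argument changes by at most $2\eta$. As $4\eta<2\pi$, the winding number is zero, and (\ref{count}) is proved.

If $a\ne0$, then $F\to-a$ at infinity, so there are equally many minima and saddles. Integrating (\ref{count}) over $\R$ gives $\int b_\Phi=\sum_{\text{saddles}}\Phi-\sum_{\text{minima}}\Phi$. If $a=0$, there is one extra minimum, and integrating up to a large $T$ gives $\Lambda(\mu)=\sum_{\text{minima}}\Phi-\sum_{\text{saddles}}\Phi$. Substitution in (\ref{critical sum}) finishes the proof.
\end{proof}

\begin{remark}
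The integral in (\ref{formula a}) is what applied topologists call a total persistence; see \cite{CoEdHaMi}. Here it plays the part of the Nevanlinna counting function.
\end{remark}

\section{Reduction to balanced measures}

We call a compact set $E$ \emph{analytic} if it is the union of finitely many disjoint closed Jordan domains $E_1,\dots,E_n$ with real analytic boundaries. We use two classical facts, for which see \cite{Gara} and \cite[Chapter I]{Garn}.

\begin{enumerate}
\item[(A)] For each nonempty compact $K$ there is a decreasing sequence of analytic sets $E^k$, containing $K$ in their interiors, such that $\gamma(E^k)\to\gamma(K)$ and every neighbourhood of $K$ contains $\partial E^k$ for large $k$. One takes the complements of an exhaustion of the unbounded component of $\widehat\C\setminus K$.

\item[(B)] If $E$ is analytic, there are functions $f$ and $\psi$, the Ahlfors and Garabedian functions, that are holomorphic near the closure of $\widehat\C\setminus E$ and satisfy
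\begin{equation*}
f(\infty)=0,\qquad f'(\infty)=\gamma(E),\qquad\psi(\infty)=1,
\end{equation*}
and
\begin{equation*}
|f|=1\quad\text{and}\quad f\psi\,dz=i|\psi|\,|dz|\qquad\text{on }\partial E.
\end{equation*}
In particular $\int_{\partial E}|\psi|\,|dz|=2\pi\gamma(E)$. Moreover $\psi$ has a single-valued holomorphic logarithm near the closure of $\widehat\C\setminus E$, which we normalize by $\log\psi(\infty)=0$.
\end{enumerate}

\subsection{The entropy of a balanced measure}

\begin{definition}
Let $E$ be analytic. A probability measure $\nu$ on $\partial E$ is \emph{balanced} if $U^\nu$ is continuous, is constant on each $E_j$, and has strictly positive outer normal derivative on $\partial E$.
\end{definition}

For such $\nu$, let $F$ be the restriction of $\CC\nu$ to $\C\setminus E$. By reflection, $F$ extends holomorphically across $\partial E$, where it has no zeros, and
\begin{equation}
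d\nu=\frac{F\,dz}{2\pi i}=\frac{|F|\,|dz|}{2\pi}=\frac{\ast dU^\nu}{2\pi}\qquad\text{on }\partial E. \label{density}
\end{equation}
Thus balanced measures are representing measures for the point at infinity. The inequality in the next lemma is a direct consequence of Garabedian's theory.

\begin{lemma}
\label{entropy}If $\nu$ is balanced, then
\begin{equation}
\Lambda(\nu)=-\int\log|F|\,d\nu\le\log\gamma(E). \label{entropy bound}
\end{equation}
The measure $d\nu_E\equiv\frac{|\psi|\,|dz|}{2\pi\gamma(E)}$ is balanced, and gives equality.
\end{lemma}

\begin{proof}
Let $\tau_j$ be the value of $U=U^\nu$ on $E_j$, and let $c_1,c_2,\dots$ be the finitely many zeros of $F$ in $\C\setminus E$, repeated according to multiplicity. Along each $\partial E_j$ the winding number of $F$ is $-1$, so by (\ref{density}),
\begin{equation*}
\int_{\partial E}\omega=2\pi\int(\log|F|-1)\,d\nu+2\pi\sum_j\tau_j.
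\end{equation*}
Off $E$ the form $\omega$ is closed. Stokes' theorem, (\ref{residue}) and (\ref{infinity zero}) give
\begin{equation*}
\int\log|F|\,d\nu=\sum_iU(c_i)-\sum_j\tau_j.
\end{equation*}
Suppose $t$ differs from all the numbers $\tau_j$ and $U(c_i)$. By Lemma \ref{jordan} and the argument principle, the number of sets $E_j$ in a basin at level $t$ exceeds the number of zeros $c_i$ in it by one. Hence
\begin{equation*}
b_\nu(t)=\#\{j:\tau_j<t\}-\#\{i:U(c_i)<t\}.
\end{equation*}
Taking $t$ large shows that there are $n-1$ zeros. Integration in $t$ now gives $\Lambda(\nu)=\sum_j\tau_j-\sum_iU(c_i)$, which is the equality in (\ref{entropy bound}).

Since $F\log\psi=O(|z|^{-2})$ at infinity, (\ref{density}) shows that $\int\log\psi\,d\nu=0$. So by the concavity of the logarithm,
\begin{equation*}
\log\gamma(E)=\log\int\frac{|\psi|}{|F|}\,d\nu\ge\int\log\frac{|\psi|}{|F|}\,d\nu=-\int\log|F|\,d\nu.
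\end{equation*}
Finally, by (B) and Cauchy's formula, $\CC\nu_E$ vanishes in the interior of $E$ and equals $f\psi/\gamma(E)$ outside $E$. Thus $\nu_E$ is balanced, and $|\psi|/|F|$ is constant on $\partial E$, which gives equality.
\end{proof}

\subsection{Lowering a potential}

We now pass from balanced measures to arbitrary ones.

\begin{proposition}
\label{upper bound}Every probability measure $\mu$ on a compact set $K$ satisfies $\Lambda(\mu)\le\log\gamma(K)$.
\end{proposition}

\begin{proof}
We may assume that $U=U^\mu$ is bounded below, since otherwise $\Lambda(\mu)=-\infty$. By (A) it suffices to prove $\Lambda(\mu)\le\log\gamma(E)$ for an analytic set $E$ containing $K$ in its interior. Put $t_j=\inf_{E_j}U$ and $t_0=\min_jt_j$.

For $\tau\in\R^n$, let $H_\tau$ be the continuous function on $\C$ that equals $\tau_j$ on $E_j$, is harmonic off $E$, and has a finite limit
\begin{equation*}
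c(\tau)\equiv\lim_{z\to\infty}\left(H_\tau(z)-\log|z|\right).
\end{equation*}
Then $H_0$ is the Green function, the map $\tau\mapsto H_\tau$ is affine, and $|H_\tau-H_{\tau'}|\le\max_j|\tau_j-\tau_j'|$. Consider the set
\begin{equation*}
\mathcal A\equiv\left\{\tau:\ t_0\le\tau_j\le t_j\text{ for all }j,\text{ and }H_\tau\text{ is subharmonic on }\C\right\}.
\end{equation*}
It is compact and contains $(t_0,\dots,t_0)$. Choose $\tau\in\mathcal A$ with $\sum_j\tau_j$ maximal, and write $H=H_\tau$. We have $H\le U$ on $E$, and $U-H$ is bounded and harmonic off $E$, and continuous up to $\partial E$. So by the maximum principle,
\begin{equation}
H\le U\text{ on }\C,\qquad c(\tau)\le0. \label{below}
\end{equation}

We claim that
\begin{equation}
b_H(s)\le b_\mu(s),\qquad s\in\R. \label{fewer}
\end{equation}
Let $L$ be a basin of $H$ at level $s$. Each $E_j$ is either contained in $L$ or disjoint from it, and by the minimum principle $L$ contains at least one $E_j$. Suppose that $U\ge s$ throughout $L$. Define $W=s$ on $L$ and $W=H$ elsewhere. Then $W$ is continuous and subharmonic, and takes a constant value $\tau_j'$ on each $E_j$, where
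\begin{equation*}
\tau_j\le\tau_j'\le t_j\text{ for all }j,\qquad\tau'\ne\tau.
\end{equation*}
The maximum principle gives $H_{\tau'}\ge W$, with equality on $E$. Hence $H_{\tau'}$ has the sub-mean value property at each point of $E$, and is subharmonic on $\C$. Thus $\tau'\in\mathcal A$, contradicting the choice of $\tau$. So $L$ meets $\{U<s\}$, and by (\ref{below}) it contains a basin of $U$ at level $s$. This proves (\ref{fewer}).

The normal derivative of $H$ is nonnegative but may vanish, so we perturb it. For $0<\varepsilon<1$ put
\begin{equation*}
H^\varepsilon\equiv H_{(1-\varepsilon)\tau}=(1-\varepsilon)H+\varepsilon H_0,\qquad c_\varepsilon\equiv c\left((1-\varepsilon)\tau\right).
\end{equation*}
By Hopf's lemma $H^\varepsilon$ has positive outer normal derivative, and so $H^\varepsilon=U^{\nu_\varepsilon}+c_\varepsilon$ for a balanced measure $\nu_\varepsilon$. By (\ref{finite T}) and Lemma \ref{entropy}, for a fixed large $T$ and all $\varepsilon$,
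\begin{equation}
T-\int_{-\infty}^Tb_{H^\varepsilon}(s)\,ds-c_\varepsilon=\Lambda(\nu_\varepsilon)\le\log\gamma(E). \label{perturbed}
\end{equation}

Every basin of $H^\varepsilon$ contains some $E_j$. Hence $b_{H^\varepsilon}\le n$, and $b_{H^\varepsilon}(s)=0$ for $s\le-\max_j|\tau_j|$. Now fix $s\notin\{\tau_1,\dots,\tau_n\}$. For small $\varepsilon$, the sets $\{H<s\}$ and $\{H^\varepsilon<s\}$ contain the same $E_j$, and any two of these that are joined by a path in the first set are joined by the same path in the second. Thus $b_{H^\varepsilon}(s)\le b_H(s)$ for small $\varepsilon$. Letting $\varepsilon\to0$ in (\ref{perturbed}), and then using (\ref{below}) and (\ref{fewer}), we obtain
\begin{equation*}
\log\gamma(E)\ge T-\int_{-\infty}^Tb_H(s)\,ds-c(\tau)\ge T-\int_{-\infty}^Tb_\mu(s)\,ds=\Lambda(\mu).\qedhere
\end{equation*}
\end{proof}

\section{Conclusion of the proofs}

Fix a smooth radial probability density $\varphi$ supported in the unit disc, and write $\mu_\varepsilon=\mu\ast\varphi_\varepsilon$ with $\varphi_\varepsilon=\varepsilon^{-2}\varphi(\cdot/\varepsilon)$. If $\mu\in\PP$, then $\CC\mu_\varepsilon\to\CC\mu$ uniformly, and therefore
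\begin{equation}
\int h(\CC\mu_\varepsilon)\,d\mu_\varepsilon\to\int h(\CC\mu)\,d\mu,\qquad\text{for all continuous }h. \label{mollify}
\end{equation}

\subsection{Proof of Theorem \ref{capacity theorem}}

Take $E^k$ as in (A). A subsequence of the measures $\nu_{E^k}$ converges weakly to a probability measure $\mu$ on $K$. By Lemmas \ref{usc} and \ref{entropy},
\begin{equation*}
\Lambda(\mu)\ge\lim_k\log\gamma(E^k)=\log\gamma(K).
\end{equation*}
Together with Proposition \ref{upper bound}, this proves (\ref{main compact}).

We turn to (\ref{main open}). Let $\mu\in\PP$ be supported in $G$, and put $h_N(w)=\max\{\log|w|,-N\}$. We first show that
\begin{equation}
\int h_N(\CC\mu)\,d\mu\ge-1-\log\gamma(G). \label{truncated}
\end{equation}
By (\ref{mollify}) we may assume that $\mu$ has a smooth density. Choose two smooth probability densities $\rho_1,\rho_2$, radial about points $z_1,z_2$, and supported in disjoint closed discs on which the density of $\mu$ is positive. For small $s\in\R^4$, the measure
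\begin{equation*}
\mu^s\equiv\mu+\left(s_1\partial_x\rho_1+s_2\partial_y\rho_1+s_3\partial_x\rho_2+s_4\partial_y\rho_2\right)dx\,dy
\end{equation*}
lies in $\PP$ and has the same support as $\mu$. Outside the $j^{th}$ disc, the Cauchy transforms of $\partial_x\rho_j$ and $\partial_y\rho_j$ are $-(z-z_j)^{-2}$ and $-i(z-z_j)^{-2}$. So the map $(z,s)\mapsto\CC\mu^s(z)$ is a submersion, and by the parametric Sard theorem, $0$ is a regular value of $\CC\mu^s$ for almost every $s$. For such $s$, (\ref{formula zero}) and Proposition \ref{upper bound} give
\begin{equation*}
\int h_N(\CC\mu^s)\,d\mu^s\ge-1-\Lambda(\mu^s)\ge-1-\log\gamma(G).
\end{equation*}
Letting $s\to0$ proves (\ref{truncated}). Letting $N\to\infty$ shows that the supremum in (\ref{main open}) is at most $\log\gamma(G)$.

Conversely, let $K\subset G$ be compact and nonempty. Choose an analytic set $E\supset K$ with $\partial E\subset G$, and let $\nu=\nu_E$. The boundary values of $\CC\nu$ are $0$ from inside and $F=f\psi/\gamma(E)$ from outside. By the Plemelj formulas and Lemma \ref{limit lemma} in the appendix,
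\begin{equation*}
\lim_{\varepsilon\to0}\int h_N(\CC\nu_\varepsilon)\,d\nu_\varepsilon=\int\int_0^1h_N\left(uF(x)\right)du\,d\nu(x).
\end{equation*}
As $N\to\infty$, the right side decreases to $-1+\int\log|F|\,d\nu=-1-\log\gamma(E)$. Hence
\begin{equation*}
\liminf_{\varepsilon\to0}\left(-1-\int\log|\CC\nu_\varepsilon|\,d\nu_\varepsilon\right)\ge\log\gamma(E)\ge\log\gamma(K).
\end{equation*}
Since the mollification $\nu_\varepsilon$ belongs to $\PP$ and is supported in $G$ for small $\varepsilon$, the proof is complete. \qed

\subsection{Proof of Theorem \ref{distribution theorem}}

Suppose first that $\mu$ has a smooth density, and set
\begin{equation*}
N(a)\equiv\int\log|w-a|\,d\lambda_\mu(w)-\log|a|,\qquad\text{so that }\Delta N=2\pi(\lambda_\mu-\delta_0).
\end{equation*}
By Sard's theorem and (\ref{formula a}), $N\ge0$ almost everywhere. Also $N(a)=0$ for $|a|>\sup|\CC\mu|$, since $\Phi_a$ then has no critical points. Thus for smooth subharmonic $v$,
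\begin{equation}
\int v(\CC\mu)\,d\mu-v(0)=\frac1{2\pi}\int_\C N\,\Delta v\,dA\ge0, \label{green}
\end{equation}
where $dA$ is area measure. The inequality extends to all $\mu\in\PP$ by (\ref{mollify}), and to all subharmonic $v$ by decreasing approximation. This proves (\ref{jensen inequality}).

The remaining assertions rest on the next lemma, in which we count the constant $-\infty$ as subharmonic.

\begin{lemma}
\label{envelope}For continuous $h:\C\to\R$, the function $\widehat h(a)\equiv\inf_{\mu\in\PP}\int h(a+\CC\mu)\,d\mu$ is the largest subharmonic minorant of $h$.
\end{lemma}

\begin{proof}
By (\ref{jensen inequality}), every subharmonic minorant of $h$ is at most $\widehat h$. Let $\mu$ be normalized area measure on $\{|z|\le1/r\}$. Then $\CC\mu(z)=r^2\overline z$ on this disc, and $|\CC\mu|\le r$ everywhere. So $\lambda_\mu$ is normalized area measure on $\{|w|\le r\}$, and letting $r\to0$ gives $\widehat h\le h$. As an infimum of continuous functions, $\widehat h$ is upper semicontinuous. It therefore suffices to prove that
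\begin{equation}
\widehat h(a)\le\int g(a+\CC\mu)\,d\mu \label{submean}
\end{equation}
for every continuous function $g>\widehat h$ on the disc $B=\{|w-a|\le r\}$.

By compactness there are $\nu_1,\dots,\nu_k\in\PP$ such that, for each $w\in B$, at least one of them satisfies $\int h(w+\CC\nu_i)\,d\nu_i<g(w)$. Tile the plane with squares $Q$ of side $\delta$, with centers $c_Q$ and masses $m_Q=\mu(Q)=O(\delta^2)$. When $m_Q>0$, let $\nu_Q$ be one of the measures $\nu_i$ that works for $w=a+\CC\mu(c_Q)$. Let $\sigma_Q$ be the image of $m_Q\nu_Q$ under $y\mapsto c_Q+m_Qy$, and put $\sigma=\sum_Q\sigma_Q\in\PP$. The measure $\sigma_Q$ is supported within $O(\delta^2)$ of $c_Q$, and the scaling is chosen so that
\begin{equation*}
\CC\sigma_Q(c_Q+m_Qy)=\CC\nu_Q(y).
\end{equation*}

Let $z\in\supp\sigma_Q$. If $Q'$ does not touch $Q$, then $\sigma_{Q'}$ and $\mathbf 1_{Q'}\mu$ have equal mass and are supported in $Q'$, so that
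\begin{equation*}
\left|\CC\sigma_{Q'}(z)-\CC(\mathbf 1_{Q'}\mu)(c_Q)\right|\le C\frac{\delta\,m_{Q'}}{|c_Q-c_{Q'}|^2}.
\end{equation*}
These errors sum to $O(\delta\log\frac1\delta)$. The nine remaining squares contribute $O(\delta)$ to $\CC\mu(c_Q)$, and the eight neighbours of $Q$ contribute $O(\delta)$ to $\CC\sigma(z)$. Altogether,
\begin{equation*}
\CC\sigma(c_Q+m_Qy)=\CC\mu(c_Q)+\CC\nu_Q(y)+O\left(\delta\log\tfrac1\delta\right),\qquad y\in\supp\nu_Q,
\end{equation*}
uniformly in $Q$ and $y$. Since $h$ is uniformly continuous on bounded sets,
\begin{equation*}
\widehat h(a)\le\int h(a+\CC\sigma)\,d\sigma\le\sum_Qm_Q\,g\left(a+\CC\mu(c_Q)\right)+o(1).
\end{equation*}
Letting $\delta\to0$ gives (\ref{submean}).
\end{proof}

A theorem of Poletsky \cite{Pol} and of Bu and Schachermayer \cite{BuSc} states that the largest subharmonic minorant of $h$, evaluated at $a$, is the infimum of $\int_0^{2\pi}h(f(e^{i\theta}))\frac{d\theta}{2\pi}$ over all $f$ holomorphic near the closed unit disc with $f(0)=a$. Combined with Lemma \ref{envelope}, this gives (\ref{transference}).

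To prove density, let $\nu_1,\nu_2\in\PP$ and $0<t<1$. Let $\mu$ be the sum of the image of $t\nu_1$ under $y\mapsto R+ty$ and the image of $(1-t)\nu_2$ under $y\mapsto-R+(1-t)y$. As $R\to\infty$ we have $\lambda_\mu\to t\lambda_{\nu_1}+(1-t)\lambda_{\nu_2}$. Hence the closure of $\{\lambda_\mu:\mu\in\PP\}$ is convex. If a Jensen measure $\lambda$ lay outside this closure, the Hahn-Banach theorem would give a continuous $h$ with $\int h\,d\lambda<\widehat h(0)$. But Lemma \ref{envelope} shows that
\begin{equation*}
\widehat h(0)\le\int\widehat h\,d\lambda\le\int h\,d\lambda,
\end{equation*}
a contradiction. \qed

\begin{remark}
Melnikov's identity \cite{Mel} states that the Menger curvature of $\mu\in\PP$ is $c^2(\mu)=6\int|\CC\mu|^2d\mu$. Taking $v(w)=|w|^2$ in (\ref{green}), we obtain a formula of Crofton type for smooth densities,
\begin{equation*}
c^2(\mu)=\frac{12}{\pi}\int_\C\int_\R b_{\Phi_a}(t)\,dt\,dA(a).
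\end{equation*}
\end{remark}

\subsection{Proof of Corollary \ref{sharp}}

For $f$ holomorphic near the closed disc with $f(0)=0$, the analogues of (\ref{riesz}) and (\ref{kolmogorov}) for normalized length on the circle are the theorems of Pichorides \cite{Pic} and Davis \cite{Davi}. Their constants remain sharp under the normalization $f(0)=0$. For the first, use dilates of $\left(\frac{1+z}{1-z}\right)^\beta-1$ with $\beta\uparrow\frac1p$, multiplied by $i$ if $p>2$. For the second, use dilates of $\log\frac{1+z}{1-z}$.

Now apply (\ref{transference}) to
\begin{equation*}
h(w)=A^p|\re w|^p-|\im w|^p\qquad\text{and}\qquad h(w)=A|\re w|-t\,\chi(|\im w|),
\end{equation*}
where $\chi$ is any continuous function with $0\le\chi\le\mathbf 1_{(t,\infty)}$. It shows that each inequality holds on $\PP$ with a given constant $A$ if and only if it holds on the circle with that constant. \qed

\section{Appendix: principal values for singular measures}

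Here we identify the limit of $\lambda_{\mu_\varepsilon}$ for measures that need not have a density. Put
\begin{equation*}
\CC_\varepsilon\mu(x)\equiv\int_{|w-x|>\varepsilon}\frac{d\mu(w)}{x-w},\qquad
\mathcal M\mu(x)\equiv\sup_{\varepsilon>0}\left(|\CC_\varepsilon\mu(x)|+\frac{\mu\{|w-x|\le\varepsilon\}}{\varepsilon}\right).
\end{equation*}

\begin{definition}
A compactly supported probability measure $\mu$ is \emph{tame} if the following two conditions hold for $\mu$-almost every $x$.
\begin{enumerate}
\item The limit $\operatorname{pv}\CC\mu(x)=\lim_{\varepsilon\to0}\CC_\varepsilon\mu(x)$ exists.
\item The measures $\mu_{x,\varepsilon}(A)=\varepsilon^{-1}\mu(x+\varepsilon A)$ converge vaguely to $\vartheta(x)\mathcal H^1|_{L_x}$, where $0\le\vartheta(x)<\infty$ and $L_x$ is a line through the origin with unit normal $n(x)$.
\end{enumerate}
We then define
\begin{equation*}
\widetilde\CC\mu(x,u)\equiv\operatorname{pv}\CC\mu(x)+\pi u\,\vartheta(x)\overline{n(x)},\qquad d\widetilde\mu\equiv d\mu(x)\,\frac{du}2,\qquad-1\le u\le1.
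\end{equation*}
\end{definition}

At points of zero density, $\widetilde\CC\mu$ is simply the principal value. A smooth density on finitely many disjoint smooth closed curves is tame, with $\mathcal M\mu$ bounded, and $\widetilde\CC\mu$ then runs over the segment joining the two boundary values. More generally, suppose $\mu$ has no atoms and the Cauchy operator is bounded on $L^2(\mu)$. Then $\mu$ is tame and $\mathcal M\mu\in L^p(\mu)$ for all $p<\infty$, by \cite{Tol1} and \cite{Leg}.

\begin{lemma}
\label{limit lemma}Let $\mu$ be tame with $\mathcal M\mu\in L^p(\mu)$ for some $p>0$, and let $h$ be continuous with $|h(w)|\le C(1+|w|^p)$. Then
\begin{equation*}
\lim_{\varepsilon\to0}\int h(\CC\mu_\varepsilon)\,d\mu_\varepsilon=\int h(\widetilde\CC\mu)\,d\widetilde\mu.
\end{equation*}
\end{lemma}

\begin{proof}
The integral on the left equals $\iint h(\CC\mu_\varepsilon(x+\varepsilon y))\,\varphi(y)\,dA(y)\,d\mu(x)$. The kernel $k=\CC\varphi$ is smooth and odd, and equals $1/z$ for $|z|\ge1$. We have
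\begin{equation*}
\CC\mu_\varepsilon(x+\varepsilon y)=\CC_\varepsilon\mu(x)+\int\kappa_y\,d\mu_{x,\varepsilon},\qquad\kappa_y(v)\equiv k(y-v)-k(-v)\mathbf 1_{\{|v|>1\}}.
\end{equation*}
For $|y|\le1$, the function $\kappa_y$ is continuous off the unit circle, and $|\kappa_y(v)|\le C(1+|v|)^{-2}$. Since $\mu_{x,\varepsilon}\{|v|\le r\}\le r\mathcal M\mu(x)$, the left side is at most $C\mathcal M\mu(x)$ in modulus. For the same reason, for almost every $x$,
\begin{equation*}
\int\kappa_y\,d\mu_{x,\varepsilon}\to\vartheta\int_{L_x}\kappa_y\,d\mathcal H^1=\pi\vartheta\,\overline n\int\sgn\left((y-y')\cdot n\right)\varphi(y')\,dA(y').
\end{equation*}
Here we used that $k$ is odd, and that the Cauchy transform of length on $L_x$, integrated symmetrically at infinity, is $\pi\overline n\sgn(z\cdot n)$. The last integral equals $2P(y\cdot n)-1$, where $P$ is the continuous distribution function of $y\cdot n$ under $\varphi\,dA$. It is therefore uniformly distributed on $[-1,1]$. The lemma now follows by dominated convergence.
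\end{proof}

Applying the lemma to $v$, and to the functions $h$ in the proof of Corollary \ref{sharp}, we obtain the following extension.

\begin{corollary}
Let $\mu$ be tame with $\mathcal M\mu\in L^p(\mu)$, and replace $(\CC\mu,\mu)$ by $(\widetilde\CC\mu,\widetilde\mu)$. Then (\ref{jensen inequality}) holds for all continuous subharmonic $v$ with $|v(w)|\le C(1+|w|^p)$. Moreover (\ref{riesz}) holds if $p>1$, and (\ref{kolmogorov}) holds if $p\ge1$.
\end{corollary}

The integrability assumption cannot be omitted. For the arcsine law on $[-1,1]$, the function $\widetilde\CC\mu$ is purely imaginary and nonzero, while $\mathcal M\mu\in L^p(\mu)$ only for $p<1$.

\end{document}
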